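# Eigenfunctions in analytic magnetic wells are WKB states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonthonneau and Raymond constructed formal WKB quasimodes in a planar analytic magnetic well. We prove that their series are analytic symbols, as conjectured by Deleporte, and that the true eigenfunctions equal $e^{-S/h}(a+O(e^{-c/h}))$ on a fixed neighbourhood of the well. The result holds on Riemannian manifolds of any even dimension, for all low-lying levels, without non-resonance conditions. Analyticity is assumed only near the well. We also show that the factorial bound on the coefficients is optimal, and that analyticity cannot be replaced by smoothness.

## 1. Introduction

### Setting

Let $(M,g)$ be a smooth Riemannian manifold of dimension $2n$, let $A$ be a smooth real 1-form, and put $B=dA$. The magnetic Laplacian $\mathscr L_h$ is the Friedrichs (Dirichlet) operator of the form
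$$q_h(u)=\int_M|(-ih\,d-A)u|^2,\qquad u\in C_c^\infty(M).$$
Define $\mathbf B$ by $g(\mathbf Bu,v)=B(u,v)$. The intensity $b(x)$ is the sum of the positive eigenvalues of $i\mathbf B_x$. We fix $x_0\in M$, put $b_0=b(x_0)$, and consider two hypotheses.

**(H1)** In some chart centred at $x_0$, both $g$ and $A$ are real-analytic near $0$. The form $B_0=B(x_0)$ is non-degenerate, $db(x_0)=0$, and the Hessian $b''$ at $x_0$ is positive definite.

**(H2)** For each neighbourhood $U$ of $x_0$ there is $\delta>0$ such that $q_h(u)\ge(b_0+\delta)h\|u\|^2$ for all $u\in C_c^\infty(M\setminus\overline U)$ and all small $h$.

Hypothesis (H2) says that $x_0$ is the only deepest well. It holds for open $M\subset\mathbb R^2$ if $\inf_{M\setminus U}B>b_0$ for all $U$, because $q_h(u)\ge h\int B|u|^2$. It also holds when $\overline M$ is compact, the data are smooth up to the boundary, and $x_0$ is the only minimum point of $b$ on $\overline M$. This follows from the inequality $(1+Ch^{1/4})q_h(u)\ge h\int(b-Ch^{1/4})|u|^2$ of [HM].

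After a linear change of coordinates and a change of gauge, $g(0)=\mathrm{Id}$ and $A(0)=0$.

### Previous results

* **Eigenvalues.** Asymptotic expansions are due to Helffer–Kordyukov [HK] and Raymond–Vũ Ngọc [RV] for $n=1$, and to Morin [M] and Kordyukov [K] for general $n$. The remainders are powers of $h$.
* **Formal WKB solutions.** Bonthonneau and Raymond [BR] constructed them in the plane, with errors $O(h^{J+2})$ and no bound on the coefficients. The paper [GNRV] extends this to smooth surfaces, modulo flat functions. It obtains exponentially weighted approximations of eigenfunctions for radial fields only.
* **Decay.** The paper [GRV] assumes that $B$ is bounded and holomorphic in a strip around all of $\mathbb R^2$, with a further global bound. It proves decay, and approximation up to powers of $h$, with a weight $e^{\varepsilon d(x)/h}$ for some small $\varepsilon$. The true weight $e^{\operatorname{Re}S/h}$ is left open.
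* **Tunnelling.** Under global partial analyticity, symmetry and small-variation hypotheses, [FGMR] approximates the planar ground state by a different Ansatz, with a sharp weight in one phase-space variable. The authors note that such an approximation is not known for the Ansatz of [BR].
* **Toeplitz operators.** Deleporte [D] constructed exponentially accurate WKB ground states for analytic Toeplitz operators on Kähler manifolds. In the introduction of [D] he conjectures that the magnetic WKB expansions are analytic symbols too.

I know of no earlier WKB construction for such wells when $n\ge2$.

### New results

An *analytic symbol* is a formal series $a=\sum a_jh^j$ whose coefficients are holomorphic on a common complex neighbourhood of $0$ and satisfy $|a_j|\le C^{j+1}j!$ there. Its *realization* is $a^h=\sum_{j\le\delta/h}a_jh^j$, with $\delta>0$ small and fixed.

Define $F$ by $iB_0(Fu,v)=-b''(u,v)$. Its eigenvalues are $\pm\nu_1,\dots,\pm\nu_n$ with $\nu_k>0$ (see §2). Put $\mathsf d=\min(1,\operatorname{dist}(\cdot,x_0))$.

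**Theorem 1.** *Assume (H1). There are $E_0\in\mathbb R$ and a holomorphic germ $S$, with $S(0)=0$, $dS(0)=0$ and $\operatorname{Re}S''(0)>0$, with the following properties. Let*
$$E\in\mathcal E:=\{E_0+\nu\cdot\gamma:\gamma\in\mathbb N^n\},\qquad I_E=\{\gamma:E_0+\nu\cdot\gamma=E\},\qquad m=\#I_E .$$

**(a)** *There are a row $\mathbf a=(a_\gamma)_{\gamma\in I_E}$ of analytic symbols with linearly independent leading coefficients, and an $m\times m$ matrix $K$ of $x$-independent analytic symbols, such that, as formal series,*
$$e^{S/h}\mathscr L_h\big(e^{-S/h}\mathbf a\big)=\mathbf a\,(b_0h+h^2K).$$

*Assume also (H2). Fix a small $\eta>0$ and let $h$ be small. Then, for some $c,C>0$:*

**(b)** *The spectrum of $\mathscr L_h$ in the window $b_0h+h^2[E-\eta,E+\eta]$ consists of exactly $m$ eigenvalues, counted with multiplicity. They equal the eigenvalues of $b_0h+h^2K^h$ up to $O(e^{-c/h})$. For each fixed $\Lambda$, the windows with $E\in\mathcal E$ contain all the spectrum below $b_0h+\Lambda h^2$.*

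**(c)** *There is a neighbourhood $U$ of $x_0$, independent of $h$, on which every normalized eigenfunction $u$ of the window has the form*
$$u=h^{-n/2}e^{-S/h}\Big(\sum_{\gamma\in I_E}c_\gamma h^{-|\gamma|/2}a_\gamma^h+O(e^{-c/h})\Big),\qquad C^{-1}\le\sum|c_\gamma|\le C .$$
*The remainder estimate holds in every $C^k(U)$. Moreover $\|e^{c\,\mathsf d^2/h}u\|_{L^2(M)}\le C$.*

For $n=1$ all levels are simple, and we obtain the following strengthening of [BR].

**Corollary 2.** *The series $\sum a_jh^j$ and $\sum\mu_jh^j$ constructed in [BR] for the $\ell$-th level are analytic symbols. Under (H2), the $\ell$-th eigenpair satisfies, with the phase $S$ of [BR] and on a fixed neighbourhood of $0$,*
$$\lambda_\ell(h)=h\sum_{j\le\delta/h}\mu_jh^j+O(e^{-c/h}),\qquad u_\ell=C_h\,e^{-S/h}\Big(\sum_{j\le\delta/h}a_jh^j+O(e^{-c/h})\Big).$$

**Theorem 3 (sharpness).**

**(a)** *For $B=1+|x|^2$ on $\mathbb R^2$ and $\ell=0$, one has $(-1)^j\mu_{j+1}\ge2\,j!$ for all $j\ge0$.*

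**(b)** *On the unit disc there are smooth $g$ and $A$ that satisfy (H1) and (H2), except for analyticity, and whose normalized ground state $u_h$ satisfies*
$$\lim_{h\to0}h\log\|u_h\|_{L^2(r_1<|x|<r_2)}=0\qquad\text{for all }0<r_1<r_2<1 .$$

Thus, for smooth data, the ground state need not be of WKB form on any fixed neighbourhood of the well. The constant $c$ and the set $U$ in Theorem 1 depend on $E$ and are not explicit.

### Method

We superpose an $n$-parameter family of solutions of the eikonal equation (§2). Integration by parts in the parameters (§3) reduces all the transport equations to one equation, which is solved by a contraction (§4). Section 5 shows that the resulting states exhaust the low spectrum.

The use of unstable manifolds follows Sjöstrand [S] and Helffer–Sjöstrand [HS]. The norm in §4 is a variant of the formal norms of Boutet de Monvel and Krée [BK].

## 2. The phase

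In §§2–4 all objects are extended holomorphically near $0$, and $g$, $B$ are complex bilinear. The function $b$ extends as the sum of the eigenvalues of $i\mathbf B_x$ with positive real part.

### 2.1. Linear algebra

The Hermitian matrix $i\mathbf B_0$ has eigenvalues $\pm\beta_1,\dots,\pm\beta_n$ with $\beta_j>0$. Let $N$ be its positive spectral subspace. Since $\mathbf B_0$ is skew, $N$ is isotropic for $g(0)$ and for $B_0$. The Hermitian form $\kappa(u,v)=iB_0(u,\bar v)$ is positive definite on $N$.

We have $\kappa(u,v)=-b''(F^{-1}u,\bar v)$, so $F$ is self-adjoint for the scalar product $b''(u,\bar v)$. Since $\bar F=-F$, its eigenvalues come in pairs $\pm\nu_k$. The form $\kappa$ is negative definite on the positive spectral subspace $L$ of $F$. Therefore
$$\mathbb C^{2n}=L\oplus N,$$
and we write $x=x_L+x_N$.

### 2.2. Unstable manifolds

We use the strong unstable manifold theorem with holomorphic parameters, in the following form.

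*Let $H$ be a holomorphic vector field near $0$ that vanishes on a complex submanifold $\Sigma\ni0$. Let $T^+$ be the spectral subspace of $dH(0)$ for the eigenvalues with positive real part. Then there are a germ of invariant complex manifold $J\supset\Sigma$ with $T_0J=T_0\Sigma\oplus T^+$, and a holomorphic retraction $\varpi:J\to\Sigma$ with invariant fibres and $\ker d\varpi(0)=T^+$. As $t\to+\infty$, $e^{-tH}\to\varpi$ exponentially fast, uniformly near $0$ in $J$.*

To recall the construction, let $H'=dH(0)$, let $P_+$ be the spectral projector onto $T^+$, and put $f_q(z)=H(q+z)-H'z$ for $q\in\Sigma$. For small $y\in T^+$, Perron's equation
$$z(t)=e^{tH'}y-\int_t^0e^{(t-s)H'}P_+f_q(z(s))\,ds+\int_{-\infty}^te^{(t-s)H'}(1-P_+)f_q(z(s))\,ds$$
is solved by contraction in the norm $\sup_{t\le0}e^{-ct}|z(t)|$, holomorphically in $(y,q)$. The map $(y,q)\mapsto q+z(0)$ parametrizes $J$, and $\varpi=q$.

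Letting $t\to\infty$ shows that every $H$-invariant holomorphic function or form $\sigma$ satisfies
$$\sigma|_J=\varpi^*(\sigma|_\Sigma).\tag{1}$$

### 2.3. The guiding-centre motion

Define $Y$ by $iB(Y,\cdot)=-db$, so that $dY(0)=F$. Apply §2.2 with $\Sigma=\{0\}$. By (1), we get a manifold $\Gamma$ tangent to $L$, Lagrangian for $B$, on which $b=b_0$.

Choose holomorphic Darboux coordinates $(\theta,\tau)$ centred at $0$, with
$$iB=\sum d\tau_k\wedge d\theta_k,\qquad\Gamma=\{\tau=0\}.$$
The map $d\tau(0)$ is injective on $N$. Replacing $\theta$ by $\theta+s\tau$ with $s$ large, we make $d\theta(0)$ injective on $N$ too. A linear change $(\theta,\tau)\mapsto(G\theta,{}^tG^{-1}\tau)$ diagonalizes $F|_L$. Since $Y=b_\tau\cdot\partial_\theta-b_\theta\cdot\partial_\tau$, we then have
$$b(\theta,0)=b_0,\qquad Y_k(\theta):=\partial_{\tau_k}b(\theta,0)=\nu_k\theta_k+O(|\theta|^2).\tag{2}$$

### 2.4. The cyclotron motion

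On $T^*\mathbb C^{2n}$, with $\sigma=d\xi\wedge dx$, put $\pi=\xi+iA(x)$ and $p=g(\pi^\sharp,\pi^\sharp)$. The Hamiltonian field $H_p$ vanishes on $\Sigma=\{\pi=0\}$. We identify $\Sigma$ with $x$-space, so that $\sigma|_\Sigma=-iB$. Hamilton's equations read
$$\dot x=2\pi^\sharp,\qquad\dot\pi^\sharp=2i\mathbf B_x\pi^\sharp+O(|\pi|^2).\tag{3}$$
So §2.2 gives a manifold $J$ of dimension $3n$, with
$$T_0J=\{(\delta x,\delta\pi)=(q+v,\ iB_0(v,\cdot)):q\in\mathbb C^{2n},\ v\in N\},\qquad d\varpi=q.\tag{4}$$

Pull $\theta$, $\tau$ and $b$ back to $J$ by $\varpi$. By (4) and §2.3, both $(x,\theta)$ and $(x,\tau)$ are coordinates on $J$. By (1), $p=0$ on $J$ and the form $\xi\,dx+\tau\,d\theta$ is closed on $J$. Let $\Phi(x,\theta)$ be its primitive vanishing at $0$. Then
$$p(x,\partial_x\Phi)=0,\qquad\partial_\theta\Phi=\tau,\qquad\det\partial_\theta^2\Phi\ne0 .$$

Let $\theta_c(x)$ be the solution of $\tau(x,\theta)=0$, and define
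$$S(x)=\Phi(x,\theta_c(x)),\qquad\zeta=d\theta_c(0).$$
Then $p(x,dS)=0$ and $dS(0)=0$. The tangent space to $\{\tau=0\}$ is given by $q\in L$ in (4). Hence
$$\ker\zeta=N,\qquad(dS+iA)(x)=iB_0(x_N,\cdot)+O(|x|^2).\tag{5}$$
For real $x\neq0$ we have $\kappa(x,x)=0$, and therefore
$$\operatorname{Re}S''(0)(x,x)=\operatorname{Re}\kappa(x_N,x)=\tfrac12\big(\kappa(x_N,x_N)-\kappa(x_L,x_L)\big)>0 .$$

### 2.5. The conjugated operator

Let $X=H_p|_J$. In the coordinates $(x,\theta)$ we have $X=2(\partial_x\Phi+iA)^\sharp\cdot\partial_x$. The eikonal equation gives
$$h^{-1}e^{\Phi/h}\mathscr L_he^{-\Phi/h}=X+\tfrac12\operatorname{div}X-h\Delta,$$
where the Riemannian operators $\operatorname{div}$ and $\Delta$ act in $x$ at fixed $\theta$.

Complete $(\theta,\tau)$ to coordinates $z=(y,\theta,\tau)$ on $J$, with $\Sigma=\{y=0\}$. After a linear change of $y$,
$$X=\sum_jX_j\partial_{y_j},\qquad X_j|_{y=0}=0,\qquad X_j=2\beta_jy_j+O(|z|^2).\tag{6}$$

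At $q\in\Sigma$, $\operatorname{div}X$ is the trace of $dX(q)$. By (3) and continuity, the nonzero eigenvalues of $dX(q)$ are the $n$ eigenvalues of $2i\mathbf B_q$ with positive real part. So $\frac12\operatorname{div}X-b$ vanishes on $\Sigma$, and
$$\psi=-\int_0^\infty\big(\tfrac12\operatorname{div}X-b\big)\circ e^{-tX}\,dt$$
is a holomorphic solution of $X\psi=b-\frac12\operatorname{div}X$. With $\Delta^\psi=e^{-\psi}\Delta e^\psi$ we obtain
$$\mathcal P:=h^{-1}e^{\Phi/h-\psi}(\mathscr L_h-b_0h)e^{-\Phi/h+\psi}=X+\big(b(\theta,\tau)-b_0\big)-h\Delta^\psi .$$

From now on, $Q$ and $Q_j$ denote various $h$-independent differential operators of order at most one with holomorphic coefficients. Derivatives in $x$ at fixed $\theta$ are combinations of $\partial_y$ and $\partial_\tau$. Hence, for some holomorphic $f_0$,
$$\Delta^\psi v=\sum_jQ_j\partial_{y_j}v+f_0v\qquad\text{if }v=v(y,\theta).\tag{7}$$

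## 3. Integration over the parameters

By the holomorphic Morse lemma there are coordinates $(x,t)$ on $J$ with $\Phi=S(x)+\frac12t\cdot t$. For a formal series $f=\sum f_jh^j$ of germs on $J$, put
$$\mathcal If=\Big[e^{\frac h2\sum\partial_{t_k}^2}\big(e^\psi f\det\partial_t\theta\big)\Big]_{t=0}.$$
This is the Laplace expansion of $(2\pi h)^{-n/2}e^{S/h}\int e^{-\Phi/h+\psi}f\,d\theta$, where the integral is taken over small real $t$. The map $\mathcal I$ is $\mathbb C[[h]]$-linear. It preserves analytic symbols, by Cauchy's inequalities and $(2k)!/k!\le4^kk!$.

Let $D_k=e^{-\psi}\circ\partial_{\theta_k}|_x\circ e^\psi$. Differentiation under the integral sign and Stokes' formula produce only exponentially small boundary terms. They give the formal identities
$$h^{-1}e^{S/h}(\mathscr L_h-b_0h)e^{-S/h}\,\mathcal If=\mathcal I\mathcal Pf,\qquad\mathcal I\big((\tau_k-hD_k)f\big)=0.\tag{8}$$

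We now work in the coordinates $z=(y,\theta,\tau)$. Let $R_0$ be restriction to $\tau=0$. Let $\delta_k$ divide by $\tau_k$ the monomials that contain $\tau_k$ but none of $\tau_1,\dots,\tau_{k-1}$, and annihilate the others. Thus $1=R_0+\sum\tau_k\delta_k$. Set
$$T=\sum_kD_k\delta_k,\qquad R=R_0(1-hT)^{-1}=R_0+hRT .$$
Then $f-Rf=\sum(\tau_k-hD_k)\delta_k(1-hT)^{-1}f$, so $\mathcal IR=\mathcal I$.

By (8), the equation in Theorem 1(a) holds with $\mathbf a=\mathcal I\mathbf v$ as soon as $\mathbf v$ is a row of $\tau$-independent analytic symbols satisfying
$$R\mathcal P\mathbf v=h\,\mathbf vK.\tag{9}$$

Put $X^0=\sum(R_0X_j)\partial_{y_j}$. On $\tau$-independent series, expanding $(1-hT)^{-1}$ and using $R_0(b-b_0)=0$ gives
$$R\mathcal P=X^0+hP_1+hR_0T\mathcal Z,\tag{10}$$
where
$$P_1=R_0T(X+b-b_0)-R_0\Delta^\psi,\qquad\mathcal Z=-h\Delta^\psi+hT(1-hT)^{-1}\mathcal P .$$

To compute $P_1$, note three facts. The operator $\delta_k$ commutes with multiplication by $\tau$-independent functions. We have $R_0\delta_kb=Y_k$. In the coordinates $z$, the operator $D_k-\partial_{\theta_k}$ contains no $\theta$-derivative. Together with (6) and (7), these give
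$$P_1=\sum_kY_k(\theta)\partial_{\theta_k}+f_1(y,\theta)+\sum_jQ_j\partial_{y_j}\tag{11}$$
for some holomorphic $f_1$. We define $E_0=f_1(0)$. We will see in §5.1 that it is real.

## 4. Solving (9) in analytic symbols

### 4.1. A Banach algebra

For small $\rho,\varepsilon>0$, define
$$\Big\|\sum f_{j,\alpha}h^jz^\alpha\Big\|=\sum|f_{j,\alpha}|\,W_{j,|\alpha|},\qquad W_{j,l}=\varepsilon^j\rho^l\frac{(j+l)!}{(2j+l)!}.$$
Below, $C$ is independent of $\rho$ and $\varepsilon$, while $C_\rho$ is independent of $\varepsilon$. We always take $\varepsilon$ small in terms of $\rho$.

Since $(2j+l)!/(j+l)!\le2^{2j+l}j!$, a series of finite norm is an analytic symbol on the polydisc of radius $\rho/2$. Writing this quotient as $\prod_{i=1}^j(j+l+i)$ shows that $W_{j+j',l+l'}\le W_{j,l}W_{j',l'}$. So the norm is submultiplicative. A fixed holomorphic function vanishing to order $l$ has norm at most $C\rho^l$. For $l\ge1$,
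$$\frac{W_{j,l-1}}{W_{j,l}}=\frac{2j+l}{\rho(j+l)}\in\Big[\frac1\rho,\frac2\rho\Big],\qquad\frac{l\,W_{j+1,l-1}}{W_{j,l}}=\frac{\varepsilon\,l}{\rho(2j+l+1)}\le\frac\varepsilon\rho.\tag{12}$$
Checking on monomials, we get
$$\|\delta_kf\|\le\tfrac2\rho\|f\|,\qquad\|hQf\|\le C_\rho\varepsilon\|f\|.\tag{13}$$
In particular $\|hT\|\le C_\rho\varepsilon$ and $\|(1-hT)^{-1}\|\le2$.

Let $\Pi$ be restriction to $y=0$, and $\Pi'=1-\Pi$. For series in $(h,\theta)$, let $\|\cdot\|_-$ be the norm in which the weight of $h^j\theta^\gamma$ is divided by $1+|\gamma|$. For such series,
$$\|ff'\|_-\le\|f\|\,\|f'\|_-,\qquad\|\partial_{\theta_k}f\|_-\le\tfrac2\rho\|f\|.\tag{14}$$
The maps $\Pi R_0\partial_{y_j}$ and $\Pi R_0\partial_{\tau_k}$ only see monomials that are linear in $(y,\tau)$, so they have norm at most $2/\rho$. Hence, for any series $f$ in $(h,z)$,
$$\|\Pi R_0Qf\|_-\le C_\rho\|f\|.\tag{15}$$

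### 4.2. The main estimate

Define Banach spaces $\mathcal X$, $\mathcal Y$ of $\tau$-independent series by
$$\|v\|_{\mathcal X}=\|\Pi v\|+\varepsilon^{-1/2}\|y\cdot\partial_yv\|,\qquad\|v\|_{\mathcal Y}=\|\Pi v\|_-+\varepsilon^{-1/2}\|\Pi'v\| .$$
Fix $E\in\mathcal E$, and put
$$K=E+\tilde K,\qquad\mathcal G=P_1+R_0T\mathcal Z-E,\qquad\Theta=\Pi+h\Pi' .$$
Since $\Pi X^0=0$, formula (10) shows that (9) is obtained by applying $h\Pi+\Pi'$ to
$$(X^0+\Theta\mathcal G)\mathbf v=\Theta\mathbf v\tilde K.\tag{16}$$
Write $X^0+\Theta\mathcal G=\mathcal M_0+\mathcal M_1$, where
$$\mathcal M_0=2\sum_j\beta_jy_j\partial_{y_j}+\Big(\sum_k\nu_k\theta_k\partial_{\theta_k}+E_0-E\Big)\Pi$$
is diagonal on monomials.

**Lemma 4.** $\|\mathcal M_1\|_{\mathcal X\to\mathcal Y}\le C\rho+C_\rho\varepsilon^{1/2}$.

*Proof.* Let $\|v\|_{\mathcal X}=1$. Then $\|v\|\le1$, and $\|\partial_{y_j}v\|\le2\varepsilon^{1/2}/\rho$ by (12). From (6), (7) and (13) we get
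$$\|h\Delta^\psi v\|\le C_\rho\varepsilon,\qquad\|\mathcal Pv\|\le C_\rho,\qquad\|\mathcal Zv\|\le C_\rho\varepsilon .$$

First,
$$\Pi'\mathcal M_1v=\sum_j(R_0X_j-2\beta_jy_j)\partial_{y_j}v+\Pi'h\mathcal Gv .$$
By (6), the sum has norm at most $C\rho\,\varepsilon^{1/2}$. By (11), $h\mathcal Gv$ is a sum of terms $R_0hQf$, where $f$ is one of $v$, $\partial_{y_j}v$, $\delta_k\mathcal Zv$. So $\|h\mathcal Gv\|\le C_\rho\varepsilon$.

Second,
$$\Pi\mathcal M_1v=\Big(\sum_k(Y_k-\nu_k\theta_k)\partial_{\theta_k}+f_1(0,\theta)-E_0\Big)\Pi v+\sum_j\Pi Q_j\partial_{y_j}v+\sum_k\Pi R_0D_k\delta_k\mathcal Zv .$$
By (2), (14) and (15), the three terms have $\|\cdot\|_-$-norms at most $C\rho$, $C_\rho\varepsilon^{1/2}$ and $C_\rho\varepsilon$ respectively. ∎

### 4.3. The fixed point

Let $e_\gamma=(\theta/\rho)^\gamma$ and $\mathbf e=(e_\gamma)_{\gamma\in I_E}$. Let $\mathcal X_0\subset\mathcal X$ consist of the series containing no monomial $h^j\theta^\gamma$ with $\gamma\in I_E$. Let $\mathcal A$ be the algebra of $z$-independent series of finite norm. The map
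$$\mathcal D:\mathcal X_0^m\times\mathcal A^{m\times m}\to\mathcal Y^m,\qquad\mathcal D(\mathbf w,\tilde K)=\mathcal M_0\mathbf w-\mathbf e\tilde K,$$
is bijective, with $\|\mathcal D^{-1}\|\le C$. This follows from three estimates:

* $\beta\cdot\alpha\asymp|\alpha|$ for $\alpha\in\mathbb N^n$;
* $|\nu\cdot\gamma+E_0-E|\asymp1+|\gamma|$ for $\gamma\notin I_E$;
* $2^{-|\gamma|}\|s\|\le\|e_\gamma s\|\le\|s\|$ for $s\in\mathcal A$, by (12).

With $\mathbf v=\mathbf e+\mathbf w$, equation (16) becomes
$$(\mathbf w,\tilde K)=\mathcal D^{-1}\big(\Theta\mathbf w\tilde K-\mathcal M_1(\mathbf e+\mathbf w)\big).\tag{17}$$
We have $\|e_\gamma\|_{\mathcal X}=1$, and $\|\Theta ws\|_{\mathcal Y}\le\|w\|_{\mathcal X}\|s\|$ for $s\in\mathcal A$. Fix a ball about $0$, of radius independent of $\rho$ and $\varepsilon$, on which the quadratic term of (17) is $\frac14$-Lipschitz. Choose $\rho$ small and then $\varepsilon$ small. By Lemma 4, the right side of (17) is a contraction of this ball. Its fixed point solves (9) in analytic symbols.

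### 4.4. Leading terms

Give $h^jz^\alpha$ the order $2j+|\alpha|$. Let $\operatorname{ord}f$ be the least order of a monomial of $f$. It does not depend on the coordinates.

**Lemma 5.** *The matrix $\tilde K|_{h=0}$ is nilpotent, and $\operatorname{ord}K_{\gamma'\gamma}\ge|\gamma|-|\gamma'|$. After multiplying the symbols $a_\gamma=\mathcal Iv_\gamma$ by nonzero constants, and conjugating $K$ accordingly,*
$$\operatorname{ord}a_\gamma\ge|\gamma|,\qquad a_\gamma|_{h=0}=\zeta(x)^\gamma+O(|x|^{|\gamma|+1}).$$

*Proof.* The operators $hT$, $R$, $\mathcal P$, $X^0$ and $\mathcal I$ do not lower the order. By (10), $\mathcal G$ lowers it by at most $2$. If $v$ is independent of $y$ and $\tau$, then $R=R_0+hRT$ gives
$$\mathcal Gv=R\Big(\sum_kD_k\big((\delta_kb)v\big)-f_0v\Big)-Ev .$$
Since $(\delta_kb)(0)=0$, the order is not lowered in this case. Therefore $\mathcal M_1$ preserves each space
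$$\mathcal F_l=\{v:\operatorname{ord}\Pi v\ge l,\ \operatorname{ord}\Pi'v\ge l+2\}.$$
So the map (17) preserves the closed linear conditions $w_\gamma\in\mathcal F_{|\gamma|}$ and $\operatorname{ord}\tilde K_{\gamma'\gamma}\ge|\gamma|-|\gamma'|$. The fixed point thus satisfies them.

Now set $h=0$ in (16). The $\Pi'$-part reads $X^0\mathbf v=0$. Following the flow backwards, we see that $\mathbf v|_{h=0}$ is independent of $y$. The $\Pi$-part then reads
$$\Big(\sum Y_k\partial_{\theta_k}+f_1(0,\theta)-E\Big)\mathbf v=\mathbf v\tilde K\qquad(h=0).$$
Let $w^\circ_\gamma$ be the part of degree $|\gamma|$ of $w_\gamma|_{h=0}$. The terms of degree $|\gamma|$ in column $\gamma$ give
$$\mathcal M_0w_\gamma^\circ=\sum_{|\gamma'|=|\gamma|}(e_{\gamma'}+w^\circ_{\gamma'})\,\tilde K_{\gamma'\gamma}|_{h=0}.$$
Comparing the coefficients of $e_{\gamma'}$ shows that these entries of $\tilde K|_{h=0}$ vanish. It follows that $w_\gamma^\circ=0$.

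Thus $\tilde K_{\gamma'\gamma}|_{h=0}=0$ whenever $|\gamma'|\le|\gamma|$, and $v_\gamma|_{h=0}=e_\gamma+O(|\theta|^{|\gamma|+1})$. Finally, at $h=0$ the map $\mathcal I$ is restriction to $\theta=\theta_c(x)$ followed by multiplication by a non-vanishing function. ∎

This proves Theorem 1(a).

## 5. The true eigenfunctions

The constant $c>0$ may decrease from line to line.

### 5.1. Quasimodes

If $\delta$ is small, the $j$-th term of each realization is $O(e^{-j})$, uniformly for $j\le\delta/h$. So the realizations satisfy the equation of Theorem 1(a) up to $O(e^{-c/h})$ on a complex neighbourhood of $0$.

Let $\chi$ be a cutoff equal to $1$ near $0$. Take its support so small that the symbols are defined there and $\operatorname{Re}S\ge c|x|^2$ there. Put
$$u_\gamma=h^{-(n+|\gamma|)/2}\chi\,e^{-S/h}a_\gamma^h,\qquad\hat K_{\gamma'\gamma}=h^{(|\gamma'|-|\gamma|)/2}K^h_{\gamma'\gamma}.$$
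The matrix $\hat K$ is similar to $K^h$, and it is bounded by Lemma 5. With $\mathbf u=(u_\gamma)_{\gamma\in I_E}$, we have in every $C^k$
$$\mathscr L_h\mathbf u=\mathbf u\,(b_0h+h^2\hat K)+O(e^{-c/h}).\tag{18}$$

Let $S_2$ be the quadratic part of $S$. Lemma 5 and dominated convergence give
$$|u_\gamma|\le Ch^{-n/2}e^{-c|x|^2/h},\qquad h^{n/2}u_\gamma(\sqrt h\,\cdot)\to p_\gamma e^{-S_2}\ \text{ in }L^2(\mathbb R^{2n}),\tag{19}$$
where $p_\gamma$ is $\zeta^\gamma$ plus a polynomial of lower degree. So the Gram matrix $\mathsf G$ of $\mathbf u$ has a positive definite limit.

By (18) and the symmetry of $\mathscr L_h$, the matrix $\mathsf G^{1/2}\hat K\mathsf G^{-1/2}$ is within $O(e^{-c/h})$ of a Hermitian matrix. By the Bauer–Fike theorem and continuity of eigenvalues, the two spectra agree up to $O(e^{-c/h})$, with multiplicities. By Lemma 5, the eigenvalues of $K^h$ tend to $E$. In particular $E$ and $E_0$ are real.

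Diagonalizing the Hermitian matrix, we get an orthonormal basis $\phi_1,\dots,\phi_m$ of $\mathcal V_E=\operatorname{span}\mathbf u$ with
$$\|(\mathscr L_h-\lambda_i')\phi_i\|=O(e^{-c/h}),\qquad\lambda_i'=b_0h+Eh^2+o(h^2).\tag{20}$$
The real numbers $\lambda_i'$ are the eigenvalues of $b_0h+h^2K^h$ up to $O(e^{-c/h})$.

### 5.2. A lower bound

The next estimate is of a known type (compare [MM]). We include a proof.

**Lemma 6.** *Under (H1) and (H2),* $q_h(u)\ge h\int(b_0+c\,\mathsf d^2)|u|^2-Ch^2\|u\|^2$.

*Proof.* For a complex vector field $Z$, put $\pi_Z=-ihZ-A(Z)$. Then
$$\pi_Z^*=\pi_{\bar Z}-ih\operatorname{div}\bar Z,\qquad[\pi_Z,\pi_{Z'}]=ihB(Z,Z')-ih\,\pi_{[Z,Z']}.$$
Near $x_0$, take a smooth unitary frame $Z_1,\dots,Z_n$ of the positive spectral bundle of $i\mathbf B$. Then $(Z_j,\bar Z_j)_j$ is a unitary frame of the complexified tangent bundle, and $\sum iB(Z_j,\bar Z_j)=b$. For $u$ supported near $x_0$ we obtain
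$$q_h(u)=\sum_j\big(\|\pi_{Z_j}u\|^2+\|\pi_{\bar Z_j}u\|^2\big)=2\sum_j\|\pi_{Z_j}u\|^2+h\int b|u|^2+h\langle\pi_Vu,u\rangle,\tag{21}$$
where $V$ is a smooth vector field independent of $h$.

Expand $V$ in the frame and integrate the $\bar Z_j$-components by parts. This gives
$$|\langle\pi_Vu,u\rangle|\le C\Big(\sum_j\|\pi_{Z_j}u\|+h\|u\|\Big)\|u\| .$$
Hence $q_h(u)\ge h\int b|u|^2-Ch^2\|u\|^2$ for such $u$. We combine this with (H2) by the IMS localization formula, using a fixed partition of unity. The localization error is $O(h^2)\|u\|^2$. ∎

### 5.3. Completeness

Let $A^{\rm lin}$ be the linear part of $A$. Let $\mathscr L^0=(-i\nabla-A^{\rm lin})^2$ on $\mathbb R^{2n}$, and $\mathcal H_0=\ker(\mathscr L^0-b_0)$.

**Lemma 7.** *The functions $p_\gamma e^{-S_2}$, $\gamma\in\mathbb N^n$, span a dense subspace of $\mathcal H_0$.*

*Proof.* For $\mathscr L^0$, identity (21) holds with $h=1$ and $V=0$. So an element of the form domain lies in $\mathcal H_0$ exactly when it is annihilated by $\pi_v$ for all $v\in N$. By (5) and the isotropy of $N$, the function $e^{-S_2}$ has this property. For a polynomial $P$, it follows that $Pe^{-S_2}\in\mathcal H_0$ if and only if $P\in\mathbb C[\zeta]$.

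Rescaling (18) and passing to the limit gives $p_\gamma e^{-S_2}\in\mathcal H_0$. By triangularity, the $p_\gamma$ form a basis of $\mathbb C[\zeta]$.

The phase $S_2$ solves the eikonal equation of $\mathscr L^0$. So the finite-dimensional spaces $\{Pe^{-S_2}:\deg P\le l\}$ are invariant under $\mathscr L^0$, and hence under the orthogonal projector onto $\mathcal H_0$. Their union is dense in $L^2$, by completeness of the Hermite functions. Its projection is therefore dense in $\mathcal H_0$, and it is contained in $\mathbb C[\zeta]e^{-S_2}$. ∎

**Lemma 8.** *Let $E'\in\mathbb R$. Suppose that $\|u_h\|=1$ and $\|(\mathscr L_h-b_0h-E'h^2)u_h\|=o(h^2)$ along a sequence $h\to0$. Then $E'\in\mathcal E$, and $u_h$ cannot be orthogonal to $\mathcal V_{E'}$ along the whole sequence.*

*Proof.* By (20), the projection of $u_h$ onto $\mathcal V_E$ tends to $0$ for each level $E\ne E'$. So if the lemma fails, then $\langle u_h,u_\gamma\rangle\to0$ for every $\gamma\in\mathbb N^n$.

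We have $q_h(u_h)=b_0h+O(h^2)$, so Lemma 6 gives $\|\mathsf d\,u_h\|^2=O(h)$. Put $w_h=h^{n/2}(\chi u_h)(\sqrt h\,\cdot)$. Then $\|w_h\|\to1$. Since $A(x)=O(|x|)$, both $xw_h$ and $\nabla w_h$ are bounded in $L^2$. A subsequence therefore converges in $L^2$ to some $w$ of norm $1$, in the form domain of $\mathscr L^0$.

Passing to the limit in the equation gives $w\in\mathcal H_0$. By (19), $w$ is orthogonal to every $p_\gamma e^{-S_2}$. This contradicts Lemma 7. ∎

### 5.4. Proof of Theorem 1(b) and (c)

By Lemmas 6 and 8, the spectrum of $h^{-2}(\mathscr L_h-b_0h)$ is uniformly bounded below, and its finite limit points as $h\to0$ lie in $\mathcal E$. This gives the last assertion of (b).

Let $\mathsf P$ be the spectral projector of the window around $E$. The spectrum in this window is $b_0h+Eh^2+o(h^2)$. If $\mathsf P$ had rank greater than $m$ along a sequence, its range would contain unit vectors orthogonal to $\mathcal V_E$. This contradicts Lemma 8.

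On the other hand, (20) gives $\|(1-\mathsf P)\phi_i\|=O(e^{-c/h})$. So $\mathsf P$ has rank $m$. The $\mathsf P\phi_i$ form a basis of its range, orthonormal up to $O(e^{-c/h})$. In this basis $\mathscr L_h$ has matrix $\operatorname{diag}(\lambda_i')+O(e^{-c/h})$. This proves (b).

Now let $u$ be a normalized eigenfunction with eigenvalue $\lambda$ in the window. By the above,
$$u=\mathbf u\,\mathbf c+r,\qquad|\mathbf c|\asymp1,\qquad\|r\|=O(e^{-c/h}).$$
Together with (19), this gives the weighted bound on $M$.

By (18), there is $\mathbf c'\in\mathbb C^m$ such that $(\mathscr L_h-\lambda)r=\mathbf u\,\mathbf c'+O(e^{-c/h})$ in every $C^k$. Since
$$\langle(\mathscr L_h-\lambda)r,u_\gamma\rangle=\langle r,(\mathscr L_h-\lambda)u_\gamma\rangle=O(e^{-c/h}),$$
we get $\mathbf c'=O(e^{-c/h})$. Interior elliptic estimates lose only powers of $h$. Hence there is $c_1>0$ such that $r=O(e^{-c_1/h})$ in every $C^k$ on a fixed neighbourhood of $0$.

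Choose $U$ in that neighbourhood, so small that $\chi=1$ and $\operatorname{Re}S<c_1/2$ on $U$. Then $e^{S/h}r=O(e^{-c_1/(3h)})$ in every $C^k(U)$. This proves (c). ∎

### 5.5. Proof of Corollary 2

We identify our objects with those of [BR]. Here $z=x_1+ix_2$, and $w$ is the complexification of $\bar z$.

We have $N=\mathbb C\partial_{\bar z}$ and $p=4\pi(\partial_z)\pi(\partial_{\bar z})$. By (4), $J=\{\pi(\partial_{\bar z})=0\}$. Since $\kappa<0$ on $L$, the curve $\Gamma$ is the branch $w=w(z)$ of $\{B=b_0\}$ with $|w'(0)|<1$. Thus $(dS+iA)(\partial_{\bar z})=0$ everywhere, and $dS+iA=0$ at the points of $\Gamma$. With $S(0)=0$, these are the conditions that define the phase in [BR].

In [BR, §3], the transport equations determine the $\mu_j$ and the amplitude $a$ uniquely from two conditions: $a_0|_\Gamma$ vanishes to order $\ell$, and $\partial_z^\ell(a|_\Gamma)(0)=\ell!$. For our amplitude with $\gamma=\ell$, Lemma 5 gives the first condition. It also shows that this derivative is a constant analytic symbol with nonzero leading term. Such a symbol is invertible in $\mathcal A$ for small $\varepsilon$, by a Neumann series.

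So the amplitude of [BR] is ours multiplied by a constant analytic symbol, and $\sum\mu_jh^j=b_0+hK$. The corollary now follows from Theorem 1. ∎

## 6. Proof of Theorem 3

### (a) Factorial growth

Put $s=-|x|^2/2$ and $\varphi=-s/2+s^2/4$. Then $\Delta\varphi=1+|x|^2$, and we take $A=\nabla\varphi^\perp$. On radial functions,
$$h^{-1}e^{\varphi/h}\mathscr L_he^{-\varphi/h}=2s(1-s)\partial_s+1-2s+2h\,\partial_s\,s\,\partial_s .$$
We use the classical Riccati substitution. The series $\exp\int_0^sf$ is a formal eigenfunction, with eigenvalue $\mu=1+2hf(0)$, exactly when
$$(1-s)f=1-h\Big(f'+\frac{f-f(0)}s+f^2\Big).$$
Write $f=\sum(-h)^jf_j$, so that $f_0=(1-s)^{-1}$. By induction, every $f_j$ is holomorphic in $|s|<1$ with nonnegative Taylor coefficients, and $f_{j+1}$ dominates $f_j'$ coefficientwise. Hence $f_j(0)\ge f_0^{(j)}(0)=j!$.

Here $S=\varphi$, and the amplitude equals $1$ on $\Gamma=\{w=0\}$. So this is the solution of [BR] with $\ell=0$. We conclude that $(-1)^j\mu_{j+1}=2f_j(0)\ge2\,j!$. ∎

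### (b) A smooth well without decay of order $e^{-c/h}$

In polar coordinates $(r,\vartheta)$ on the unit disc, take $A=\frac12r^2d\vartheta$ and $g=\varrho\,|dx|^2$, where
$$\varrho=1-\frac{r^2}2+\eta\,e^{-1/r}\sum_{k\in\mathbb Z}e^{-\sqrt{|k|}}e^{ik\vartheta}.$$
This function is smooth on the closed disc. Fix $\eta>0$ so small that $\frac14\le\varrho\le1-\frac{r^2}4$. Then $b=1/\varrho$ has a unique, non-degenerate minimum at $0$. The lowest eigenvalue $\lambda$ is simple for small $h$, by [HK, Theorem 1.2].

The key property is that all angular Fourier coefficients $\varrho_k(r)$ of $\varrho$ are positive for $r>0$.

**Step 1: positivity.** We use a Perron–Frobenius argument. For $u=\sum u_k(r)e^{ik\vartheta}$ and $V_k=hk/r-r/2$,
$$q_h(u)=2\pi\sum_k\int\big(h^2|u_k'|^2+V_k^2|u_k|^2\big)r\,dr,\qquad\|u\|^2=2\pi\sum_{k,l}\int\varrho_{k-l}\,u_l\bar u_k\,r\,dr .$$
Replacing each $u_k$ by $|u_k|$ does not increase the Rayleigh quotient. So we may take the normalized ground state with all $u_k\ge0$. For $\phi_k=\sqrt r\,u_k$, the eigenvalue equation gives, for all $k$ and $l$,
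$$-h^2\phi_k''+V_k^2\phi_k=\frac{h^2}{4r^2}\phi_k+\lambda\sum_{l'}\varrho_{k-l'}\phi_{l'}\ \ge\ \lambda\varrho_{k-l}\phi_l\ \ge0.\tag{22}$$

**Step 2: a starting mode.** We have $q_h(u)\ge h\int|u|^2dx$, so $\lambda\ge h$. A cut-off Gaussian $e^{-r^2/(4h)}$ gives $\lambda\le h+O(h^2)$. Therefore $\int(1-\varrho)|u|^2dx=O(h)$, and
$$\sum_k\int(r^2+V_k^2)\phi_k^2\,dr=O(h),\qquad\sum_k\int\phi_k^2\,dr\ge\frac1{2\pi}.$$

Fix a small $\delta>0$, and let $h$ be small in terms of $\delta$. All but $O(h)$ of the last sum comes from pairs $(l,r)$ with $r\le\delta$ and $|V_l(r)|\le\delta$. These pairs have $|l|\le1/h$. So one of them, $(l,r_*)$, satisfies $\phi_l(r_*)\ge h$.

On $[r_*,5\delta]$ we have $|hl/r|\le3\delta/2$, and so $|V_l|\le5\delta$. By (22) and the maximum principle,
$$\phi_l(r)\ge h\,\frac{\sinh\big(5\delta(5\delta-r)/h\big)}{\sinh(25\delta^2/h)}\ge e^{-21\delta^2/h}\qquad\text{on }[2\delta,4\delta].$$

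**Step 3: propagation through the modes.** Let $I_j=[(j-1)\delta,(j+1)\delta]$. Put $k_3=l$, and $k_j=\lfloor j^2\delta^2/(2h)\rfloor$ for $j\ge4$ with $(j+2)\delta<1$. Let $m_j=\min_{I_j}\phi_{k_j}$. Step 2 says that $m_3\ge e^{-21\delta^2/h}$.

For $j\ge4$ we have $|V_{k_j}|\le5\delta$ on $[(j-2)\delta,(j+2)\delta]$. On that interval, the Dirichlet Green function of $-h^2\partial_r^2+25\delta^2$ is positive. On $I_j\times I_j$ it equals
$$(1+o(1))\,\frac{e^{-5\delta|r-r'|/h}}{10\delta h}\ \ge\ e^{-10\delta^2/h}.$$
Apply (22) and the maximum principle, keeping only the source $\phi_{k_{j-1}}$ on $I_j\cap I_{j-1}$. Since $|k_j-k_{j-1}|\le2/h$, we get
$$m_j\ge e^{-10\delta^2/h}\cdot\delta\cdot h\,\eta\,e^{-1/\delta}e^{-\sqrt{2/h}}\;m_{j-1}\ge e^{-11\delta^2/h}m_{j-1}.$$
Hence $m_j\ge e^{-11j\delta^2/h}\ge e^{-11\delta/h}$.

For small $\delta$, one of these intervals $I_j$ lies in $(r_1,r_2)$. So
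$$\liminf_{h\to0}h\log\|u_h\|_{L^2(r_1<|x|<r_2)}\ge-11\delta .$$
Since $\delta$ is arbitrary and $\|u_h\|=1$, the limit is $0$. ∎
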